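\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\def\D{{\bf D}}
\def\G{\mathcal{G}}
\def\S{\mathcal{S}}
\def\C{\mathcal{C}}
\def\MCG{MCG_{BLP}(\S)}
\def\st#1{\vskip .2 cm\paragraph{\bf #1}}

\begin{document}

\title[Nielsen--Thurston classification for the solenoid]{The
Nielsen--Thurston classification for the mapping class group of the
universal hyperbolic solenoid}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We classify the elements of the baseleaf preserving mapping class group of
the universal hyperbolic solenoid $\S$, that is, the orientation preserving
virtual automorphisms of a closed surface group. Every element is elliptic,
reducible or pseudo-Anosov. An elliptic element is the lift of a periodic
mapping class or a Hecke correspondence of an arithmetic surface. A
pseudo-Anosov element has a dilatation $\lambda>1$ and two invariant
laminations, to which all orbits in the Teichm\"uller space $T(\S)$ converge.
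In general these laminations are only measurable in the transverse direction:
we construct a pseudo-Anosov element without periodic points in the Thurston
closure $T(\S)\cup PML(\S)$.
\end{abstract}

\maketitle

\section{Introduction}

Sullivan \cite{Sul} introduced the universal hyperbolic solenoid $\S$ in order
to study all finite unbranched covers of a closed hyperbolic surface $S$ at
once. It is the inverse limit of these covers. Objects lifted to $\S$ from a
finite cover are called transversely locally constant (TLC), and TLC points are
dense in the Teichm\"uller space $T(\S)$. The baseleaf preserving mapping class
group $\MCG$ is the group of orientation preserving virtual automorphisms of
$\pi_1(S)$ \cite{BNS}, \cite{Od}. Thus an element is given by a homeomorphism
between two finite covers of $S$. By the solution of the Ehrenpreis conjecture
\cite{KM}, the orbits of this group in $T(\S)$ are dense.

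\v Sari\'c \cite{Sa} proved the earthquake theorem for $\S$ and attached to
$T(\S)$ a Thurston boundary $PML(\S)$, to which the action of $\MCG$ extends.
For a closed surface, the main application of such a boundary is the
Nielsen--Thurston classification of mapping classes \cite{Th}, \cite{FLP}. For
$\S$, finite subgroups were described by Markovi\'c and \v Sari\'c \cite{MS},
and stabilizers of TLC points by Biswas and Nag \cite{BN}. We know of no
classification of general elements. The classical proofs do not apply, because
$T(\S)\cup PML(\S)$ is not compact and the iterates of an element may need
covers of exponentially growing degree. Our main result is such a
classification.

We call $f\in\MCG$ {\it elliptic} if it fixes a point of $T(\S)$, and {\it
reducible} if $fC\subset C$ or $fC\supset C$ for some TLC multicurve $C$. We
call $f$ {\it pseudo-Anosov} if there are $\lambda>1$ and two transversely
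measurable laminations $\mu^{\pm}$ on $\S$, each crossing every TLC
multicurve, such that $f\mu^{\pm}=\lambda^{\pm1}\mu^{\pm}$ and
$$
\lambda^{-n}f^{\pm n}\alpha\to i(\alpha,\mu^{\mp})\,\mu^{\pm}
$$
for every geodesic current $\alpha$ on every finite cover of $S$. Precise
definitions are in Section 2.

\st{Theorem 5.2} {\it Every element of $\MCG$ is elliptic, reducible or
pseudo-Anosov. A pseudo-Anosov element is neither elliptic nor reducible.}

\vskip .2 cm

The inclusion in the reducible case can be strict, as for the stable
multicurves in Thurston's theory of rational maps \cite{DH}. For example, a
nonseparating curve has connected preimage in one double cover and
disconnected preimage in another, and a homeomorphism takes the first preimage
to a component of the second. We do not decompose reducible elements further.
The elliptic elements are described completely.

\st{Theorem 3.4} {\it An element with a bounded orbit in $T(\S)$ fixes a TLC
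point. It is either the lift of a periodic mapping class of a finite cover, or
a Hecke correspondence of an arithmetic hyperbolic structure on a finite
cover.}

\st{Corollary 5.3} {\it An element whose translation length on $T(\S)$ is zero
fixes a TLC point of $T(\S)$ or a TLC multicurve.}

\vskip .2 cm

A pseudo-Anosov element has the expected dynamics, provided that limits are
taken in the weak* topology.

\st{Theorem 6.2} {\it Let $f$ be pseudo-Anosov. For every $X\in T(\S)$, the
Liouville currents of $f^{\pm n}X$ converge projectively to $\mu^{\pm}$. The
same holds for every point of $PML(\S)$ which has positive intersection with
$\mu^{\mp}$.}

\vskip .2 cm

The laminations in $PML(\S)$ are transversely continuous, and one might hope
that $\mu^{\pm}$ are among them. In general they are not, and Thurston's fixed
point theorem fails for the solenoid.

\st{Theorem 7.1} {\it There is a pseudo-Anosov element of $\MCG$ which has no
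periodic point in $T(\S)\cup PML(\S)$.}

\vskip .2 cm

The proof replaces the iterates of $f$ by the powers of a linear operator on
the geodesic currents of a single closed surface. This is done in Section 3
with Willis's tidying procedure \cite{Wi}. The eigenvalues are at least $1$ on
filling currents, by the length minimization which Kerckhoff \cite{Ker} used
for the Nielsen realization problem. Section 4 deals with eigenvectors that do
not fill, and Section 5 proves a Perron--Frobenius theorem. The classical
classification is used only for elements lifted from a single cover.

\section{Preliminaries}

\subsection{The solenoid and its mapping class group}

Write $S=\D/G$, where $\D$ is the unit disk, and let $\hat G$ be the profinite
completion of $G$. Then $\S=(\D\times\hat G)/G$, where
$\gamma(z,t)=(\gamma z,t\gamma^{-1})$, and the baseleaf is the image of
$\D\times\{1\}$. By \cite{Od} we may identify $\MCG$ with the group of
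orientation preserving homeomorphisms $f$ of $S^1$ such that $fGf^{-1}$ is
commensurable with $G$. Such an $f$ is the boundary map of a quasi-isometry of
$\D$.

All subgroups called $H$ or $K$ below are commensurable with $G$. The relative
index $|K|=[G:K\cap G]/[K:K\cap G]$ is invariant under conjugation in $\MCG$,
as one sees by comparing Euler characteristics. We say that $f$ is {\it lifted}
if it normalizes some $H\leq G$. It then induces a mapping class of $\D/H$. If
$f^p$ normalizes $H$ for some $p>0$, then $f$ normalizes
$\bigcap_{0\leq k<p}f^kHf^{-k}$ and so is lifted.

We write $T(H)\subset T(\S)$ for the Teichm\"uller space of $\D/H$, and $d_T$
for the Teichm\"uller metric. The translation length of $f$ is
$\lim d_T(X,f^nX)/n$.

\subsection{Geodesic currents on finite covers}

Let $\G$ be the space of unoriented geodesics in $\D$. The group $\MCG$ acts on
$\G$ and preserves the relation of crossing (intersecting transversely). Let
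$\C(K)$ be the cone of $K$-invariant positive Radon measures on $\G$, with the
weak* topology. A {\it TLC current} is an element of some $\C(K)$. A {\it TLC
multicurve} is the preimage in $\D$ of a nonempty union of disjoint simple
closed geodesics on some $\D/H$. We regard it both as a subset of $\G$ and as
a counting measure.

For any $K$, a TLC current $\alpha$ has finitely many $K$-translates. We denote
their average by $E_K\alpha\in\C(K)$. For $\alpha,\beta\in\C(H)$ with $H\leq G$,
let $i(\alpha,\beta)$ be their intersection number on $\D/H$ divided by
$[G:H]$. This does not depend on $H$ and is invariant under $\MCG$. Hence
$i(E_K\alpha,\beta)=i(\alpha,\beta)$ for $\beta\in\C(K)$.

Let $L_X$ be the Liouville current of $X$, let $L$ be that of the basepoint,
and put $\ell(\alpha)=i(\alpha,L)$. For TLC points $X,Y$, Wolpert's inequality
reads
\begin{equation}\label{wol}
i(\alpha,L_Y)\leq e^{2d_T(X,Y)}\,i(\alpha,L_X).
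\end{equation}
A TLC current $c$ is {\it filling} if $i(c,\beta)>0$ for every nonzero TLC
current $\beta$. If $c\in\C(H)$, it suffices to test $\beta\in\C(H)$. A measured
lamination is {\it arational} if it is minimal and its complementary regions
are finite-sided ideal polygons. This property passes to finite covers. We use
the following facts about a closed surface $\D/H$.

\begin{enumerate}
\item[(F1)] The form $i$ is continuous on $\C(H)$, weighted closed geodesics
are dense, and the set $\{\ell=1\}$ is compact \cite{Bo}. A current $\alpha$
is determined by the function $i(\alpha,\cdot)$ \cite{Ot}.
\item[(F2)] A current which has positive intersection with every closed
geodesic is either filling or an arational measured lamination \cite{BIPP}.
\item[(F3)] If $c$ is filling, then $X\mapsto i(c,L_X)$ has a unique minimum on
$T(H)$ \cite{HS}. This extends the theorem of Kerckhoff \cite{Ker}, which
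rests on the convexity of length along earthquakes.
\end{enumerate}

\st{Lemma 2.1} {\it For a filling current $c\in\C(H)$, the function
$X\mapsto i(c,L_X)$ has a unique minimum $X(c)$ among all TLC points. We have
$X(c)\in T(H)$, and $X(fc)=fX(c)$ for all $f\in\MCG$.}

\st{Proof} If $K$ is normal in $H$, then the unique minimum on $T(K)$ is fixed
by $H$, so it lies in $T(H)$. Equivariance follows from uniqueness. $\Box$

\vskip .2 cm

A {\it box} is a set of geodesics $Q=[x_1,x_2]\times[x_3,x_4]$, where the $x_j$
are distinct and in cyclic order. Let $D(Q)$ be the distance between the
geodesics $x_2x_3$ and $x_4x_1$, which the geodesics of $Q$ separate. Let
$M(\alpha)$ be the supremum, over all unit balls, of the $\alpha$-mass of the
geodesics meeting the ball. It is bounded on compact subsets of $\C(H)$.

\st{Lemma 2.2} {\it For every box, $\alpha(Q)\leq M(\alpha)(D(Q)+1)$. If $c$ is
filling, there is $C>0$ such that $c({\rm int}\,Q)\geq D(Q)/C-C$ for every
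box.}

\st{Proof} Let $\sigma$ be the common perpendicular of $x_2x_3$ and $x_4x_1$.
Every geodesic of $Q$ meets $\sigma$, which gives the first inequality.

Every geodesic crosses the support of $c$. Otherwise an invariant measure on
its closure in the unit tangent bundle of $\D/H$ would be a current disjoint
from $c$. By compactness there are $R,\delta>0$ such that every segment of
length $R$ is crossed by $c$-mass at least $\delta$. A geodesic which crosses
$\sigma$ and is not in ${\rm int}\,Q$ forms a right triangle, possibly with an
ideal vertex, with $\sigma$ and one of $x_2x_3$, $x_4x_1$. It therefore passes
within distance $1$ of an endpoint of $\sigma$. Thus
$c({\rm int}\,Q)\geq\delta\lfloor D(Q)/R\rfloor-2M(c)$. $\Box$

\subsection{Currents and laminations on the solenoid}

A {\it current on $\S$} is a $G$-invariant positive Radon measure $\mu$ on
$\G\times\hat G$. For $H\leq G$ with closure $\hat H$, put
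$$
\mu_H(\,\cdot\,)=[G:H]\,\mu(\,\cdot\,\times\hat H)\in\C(H).
$$
Then $E_H\mu_K=\mu_H$ for $K\leq H$, and every family with this property
defines a current on $\S$. Weak* convergence means convergence of every
$\mu_H$. A TLC current $\alpha$ gives the family $E_H\alpha$. The group $\MCG$
acts continuously, by $(f\mu)_H=f(\mu_{f^{-1}Hf})$ for small $H$. For
$\alpha\in\C(H)$ we put $i(\alpha,\mu)=i(\mu,\alpha)=i(\alpha,\mu_H)$.

We call $\mu$ {\it continuous} if $\mu=\int\mu_t\,dt$, where $dt$ is the Haar
probability measure and $\mu_t$ is a weak* continuous family of measures on
$\G$. Then $\mu_{t\gamma^{-1}}=\gamma\mu_t$, the numbers $M(\mu_t)$ are bounded,
and $\mu_H$ is the average of $\mu_t$ over $\hat H$. The measured laminations
which make up $PML(\S)$, and the Liouville currents of points of $T(\S)$, are
continuous in this sense \cite{Sa}.

\st{Definition 2.3} Two boxes {\it cross} if every geodesic of one crosses
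every geodesic of the other. A current $\mu$ on $\S$ is a {\it measurable
lamination} if, for any two crossing boxes $Q$ and $Q'$, the measures
$\mu(Q\times\cdot\,)$ and $\mu(Q'\times\cdot\,)$ on $\hat G$ are mutually
singular. Equivalently, almost every conditional measure of $\mu$ over $\hat G$
is a measured lamination of $\D$.

\st{Definition 2.4} An element $f$ is {\it pseudo-Anosov} if there are
$\lambda>1$ and measurable laminations $\mu^{\pm}$, each having positive
intersection with every TLC multicurve, such that
$f\mu^{\pm}=\lambda^{\pm1}\mu^{\pm}$ and
\begin{equation}\label{ns}
\lambda^{-n}f^{\pm n}\alpha\to i(\alpha,\mu^{\mp})\,\mu^{\pm}
\qquad(n\to\infty)
\end{equation}
for every TLC current $\alpha$.

\vskip .2 cm

Clearly $\lambda$ and the projective classes of $\mu^{\pm}$ are determined by
$f$.

\section{The transfer operator and elliptic elements}

Fix $f\in\MCG$. For $H\leq G$ write $H_k=f^kHf^{-k}$ and
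$H_{[a,b]}=\bigcap_{a\leq k\leq b}H_k$. We say that $H$ is {\it tidy} if
$$
H=H_{[-a,0]}H_{[0,b]}\qquad\mbox{for all }a,b\geq0.
$$
This is the discrete form of being tidy above in the sense of Willis
\cite{Wi}. The condition is the same for $f$ and $f^{-1}$.

\st{Lemma 3.1} {\it Every finite index subgroup $K\leq G$ contains a tidy
subgroup.}

\st{Proof} The coset space $K_{[0,n+1]}/K_{[0,n+2]}$ injects into
$K_{[1,n+1]}/K_{[1,n+2]}$. So the integers $[K_{[0,n]}:K_{[0,n+1]}]$ do not
increase, and they have a constant value $d$ for $n\geq n_0$. For
$H=K_{[0,n_0]}$ we get $|H_{[a,b]}|=d^{b-a}|H|$. Thus $H_{[-a,0]}$, $H_{[0,b]}$
and their intersection have indices $d^a$, $d^b$ and $d^{a+b}$ in $H$, and
their product is $H$. $\Box$

\vskip .2 cm

For tidy $H$ we define continuous linear maps of $\C(H)$ by
$$
T\alpha=E_Hf\alpha,\qquad T^*\alpha=E_Hf^{-1}\alpha.
$$
They satisfy $i(T\alpha,\beta)=i(\alpha,T^*\beta)$. The Schauder--Tychonoff
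theorem, applied to $\alpha\mapsto T\alpha/\ell(T\alpha)$ on $\{\ell=1\}$, shows
that $T$ has a nonzero eigenvector in $\C(H)$. So does $T^*$.

\st{Lemma 3.2} {\it Let $H$ be tidy. Then $T^n=E_Hf^n$ on $\C(H)$. If $K$ is
normal in $H$, then for all large $a$ (all $a\geq0$ if $K=H$), all $n\geq a$ and
all $\alpha\in\C(H)$,}
\begin{equation}\label{mar}
E_{K\cap H_{[0,a]}}f^n\alpha=f^aT^{n-a}\alpha.
\end{equation}

\st{Proof} Put $K'=K\cap H_{[0,a]}$. The images of $H_{[0,n]}$ in $H/K$
decrease, so they are constant from some point on. For $a$ beyond this point,
$H_{[0,a]}=K'H_{[0,n]}$. Tidiness gives $H_a=H_{[0,a]}H_{[a,n]}$, and hence
$H_a=K'H_{[a,n]}$. As $f^n\alpha$ is $H_{[a,n]}$-invariant,
$$
E_{K'}f^n\alpha=E_{H_a}f^n\alpha=f^aE_Hf^{n-a}\alpha.
$$
Take $K=H$ and $a=n-1$, and apply $E_H$. This gives
$E_Hf^n\alpha=E_Hf^{n-1}T\alpha$. So $E_Hf^n=T^n$ by induction, and (\ref{mar})
follows. $\Box$

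\st{Proposition 3.3} {\it Let $c\in\C(H)$ be filling with $Tc=\lambda c$. Then
$\lambda\geq1$. If $\lambda=1$, then $f$ fixes $X(c)$.}

\st{Proof} Put $X=X(c)$. Since $L_X$ is $H$-invariant and $fX=X(fc)$,
$$
\lambda\,i(c,L_X)=i(fc,L_X)\geq i(fc,L_{fX})=i(c,L_X).
$$
By Lemma 2.1, equality holds only if $X=fX$. $\Box$

\st{Theorem 3.4} {\it If $f$ has a bounded orbit in $T(\S)$, then it fixes a
TLC point. In this case either $f$ is the lift of a periodic mapping class of
a finite cover, or a quasisymmetric map conjugates some $H\leq G$ to an
arithmetic Fuchsian group and $f$ to an element of its commensurator in
$PSL_2(\mathbb{R})$.}

\st{Proof} Since $f$ is an isometry, the orbit of the basepoint is bounded.
Take $H$ tidy. By (\ref{wol}) and Lemma 3.2 there is $C$ such that
$$
\ell(\beta)/C\leq i(T^nL,\beta)\leq C\ell(\beta)
$$
for all $n\geq0$ and $\beta\in\C(H)$. Any limit point $c$ of the averages
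$\frac1n\sum_{k<n}T^kL$ is therefore filling and satisfies $Tc=c$. By
Proposition 3.3, $f$ fixes $X(c)\in T(H)$.

Represent this point by a quasisymmetric map $h$. Then $hfh^{-1}$ is a M\"obius
map which commensurates the Fuchsian group $hHh^{-1}$. By Margulis's theorem
\cite{Ma}, either this group is arithmetic or it has finite index in its
commensurator. In the second case $f$ normalizes a finite index subgroup of
$H$, and a power of $f$ lies in that subgroup. $\Box$

\section{Invariant laminations on finite covers}

We now consider eigenvectors which do not fill. The delicate case is that of an
arational lamination $\Lambda$ on $\D/H$, which we identify with its preimage
in $\D$. An element which preserves $\Lambda$ is not known in advance to
preserve any projective transverse measure on it.

The {\it strata} of $\Lambda$ are its closed complementary polygons and the
leaves which bound no polygon. Fix an $H$-invariant transverse measure, and let
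$\rho(x,y)$ be the measure of the leaves which separate $x$ from $y$. This
makes the set of strata an $\mathbb{R}$-tree. Two distinct leaves at
$\rho$-distance zero are edges of the same polygon. A {\it side} of a stratum
$x$ is a component $U$ of $\D-x$. The leaf $\partial U$ is a limit of leaves in
$U$ and is asymptotic to none of them.

The next proof uses a sequence of closest approaches to a leaf. The idea is
akin to the canonical splitting sequences of Agol \cite{Ag}.

\st{Lemma 4.1} {\it The group of elements of $\MCG$ which preserve $\Lambda$
and a given side embeds in $\mathbb{Z}$.}

\st{Proof} The group $H$ acts freely on the polygons with finitely many orbits.
Mark a point $o_P$ in each polygon $P$ equivariantly. Fix $r$ larger than the
distance from each $o_P$ to each edge of $P$. Finiteness of the number of
orbits has two consequences.
\begin{enumerate}
\item[(a)] If $P_j\neq P_j'$ and $\rho(P_j,P_j')\to0$, then
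$d(o_{P_j},o_{P_j'})\to\infty$.
\item[(b)] If $g$ preserves $\Lambda$, then a quasi-isometry extending $g$
takes each $o_P$ to within a bounded distance of $o_{gP}$.
\end{enumerate}

{\it Step 1: the sequence of a side.} Let $U$ be a side, let $m=\partial U$,
and choose a leaf $m_0\subset U$. Consider the polygons $P$ which separate $m$
from $m_0$ and satisfy $d(o_P,m)\leq r$. The part of the $r$-neighbourhood of
$m$ beyond a given leaf of $U$ is bounded, so only finitely many of these
polygons lie beyond that leaf.

Their marked points accumulate at both endpoints of $m$. Indeed, take leaves
$m_j\to m$ in $U$, and points $z_j\in m$ with $d(z_j,m_j)=1$ which tend to a
given endpoint. Choose $\gamma_j\in H$ with $\gamma_jz_j$ bounded. Along a
subsequence, $\gamma_jm$ and $\gamma_jm_j$ converge to distinct leaves at
$\rho$-distance zero, hence to two edges of a polygon $P$. For large $j$ the
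polygon $\gamma_j^{-1}P$ separates $m$ from $m_j$, and its marked point is
within $r$ of $m$ and within a bounded distance of $z_j$.

Thus our polygons form an infinite sequence $P_1,P_2,\ldots$, ordered towards
$m$, with $\rho(P_j,m)\to0$. Its tail does not depend on $m_0$. Nor does it
change when $r$ is increased. To see this, suppose that $\rho(P_j',m)\to0$ and
that $d(o_{P_j'},m)$ is bounded. Translate by $H$ and pass to a subsequence, so
that $P_j'$ becomes a fixed polygon $P$ and the translates of $m$ converge. The
limit is an edge of $P$. Hence $d(o_{P_j'},m)<r$ eventually.

By (b), an element $g$ which preserves $\Lambda$ and $U$ therefore satisfies
$gP_j=P_{j+s}$ for large $j$, for some $s=s_U(g)\in\mathbb{Z}$. The map $s_U$
is a homomorphism, and we show that it is injective.

Fix $g$ preserving $\Lambda$. Call a side $U$ {\it neutral} if $gU=U$ and
$s_U(g)=0$. This is equivalent to $g$ fixing a sequence of leaves in $U$ which
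converge to $\partial U$. In one direction use the edges of the $P_j$ facing
$m$. In the other, note that the tail of $(P_j)$ cut off by such a leaf is
$g$-invariant.

{\it Step 2: if one side of a stratum is neutral, then all are.} Let $U$ be
neutral. As $g$ preserves orientation, it fixes all sides and all ideal
vertices of the stratum. It suffices to treat a side $U'$ such that
$\partial U$ and $\partial U'$ have a common endpoint $\xi$. Let $(P_j)$ and
$(P_k')$ be their sequences, and keep only the terms whose marked points tend
to $\xi$. These points lie in a bounded neighbourhood of a ray to $\xi$. By
(a), $o_{P_j}$ and $o_{P_k'}$ are far apart when $j$ and $k$ are large. By (b),
$g$ preserves their order along the ray. Since $g$ fixes the $P_j$, it
preserves the finite set of $P_k'$ lying between any two consecutive $P_j$ of
large index. Hence $s_{U'}(g)=0$. We call such a stratum neutral.

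{\it Step 3: if $U$ is neutral, then $P_j$ is neutral for large $j$.} Choose
$K\leq H$ with $gKg^{-1}\leq H$. For large $j$ there are infinitely many $l$
and elements $\gamma_l\in K$ with $\gamma_lP_l=P_j$. Both $\gamma_l$ and
$g\gamma_lg^{-1}$ lie in $H$ and take $P_l$ to $P_j$ when $l$ is large, so they
are equal. Thus $g$ fixes the leaves $\gamma_lm$. These leaves pass within $r$
of $o_{P_j}$, and $0<\rho(\gamma_lm,P_j)\to0$. A subsequence converges to an
edge of $P_j$ from outside, so $P_j$ is neutral.

{\it Step 4.} Suppose that a stratum $x$ is neutral, and let $y$ be any
stratum. The neutral strata in the arc $[x,y]$ form a closed set, by Step 2 and
the description of neutral sides by fixed leaves. By Step 3 the last of them
must be $y$. So $g$ fixes the endpoints of all leaves, and $g=id$. $\Box$

\st{Proposition 4.2} {\it An element $g$ which preserves an arational
lamination on a finite cover is lifted.}

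\st{Proof} Let $J$ be the group generated by $H$ and $g$. Join $xH$ to
$x\gamma g^{\pm1}H$ for all $x\in J$ and $\gamma\in H$. This makes $J/H$ a
connected, locally finite graph on which $J$ acts. The group $H$ has finitely
many orbits on the sides of polygons. Hence the stabilizer in $J$ of one such
side has finitely many orbits on $J/H$, and it is cyclic by Lemma 4.1.

We claim that the spheres about the vertex $v=H$ have bounded cardinality. We
may assume that the graph is infinite. Then a generator $\phi$ of the cyclic
group gives a quasi-isometry $j\mapsto\phi^jv$ from $\mathbb{Z}$ to the graph.
For $j,k\geq0$, every path from $v$ to $\phi^{j+k}v$ passes near $\phi^jv$. So
$j\mapsto d(v,\phi^jv)$ is additive on $\mathbb{N}$ up to a bounded error.
Therefore $d(v,\phi^jv)=\tau|j|+O(1)$ with $\tau>0$, which proves the claim.

Thus the $H$-orbits in $J/H$ have bounded size. Since $H$ has only finitely
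many subgroups of each index, the kernel of the action of $J$ has finite index
in $H$. This kernel is normalized by $g$. $\Box$

\st{Proposition 4.3} {\it Let $A$ be the support of a nonzero current in
$\C(H)$ which is not filling, and suppose that $gA\subset A$. Then either $g$
is reducible, or $A$ is arational and $g$ is lifted.}

\st{Proof} Let $Z$ be the set of axes of elements of $G$ which cross no
geodesic of $A$. It is $H$-invariant, and $g^{-1}Z\subset Z$.

If $Z$ is empty, then $A$ is arational by (F2). So $A$ is minimal on every
finite cover, which gives $gA=A$, and Proposition 4.2 applies. If $Z$ is
nonempty and no two of its geodesics cross, then $Z$ is a TLC multicurve and
$g$ is reducible.

Otherwise, consider the connected components of the crossing relation on $Z$
which have more than one element. Their closed convex hulls are the lifts of
the subsurfaces filled by $Z$, and the boundaries of the hulls form a TLC
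multicurve or are empty. Let $Y(Z)$ be the union of the hulls. By
Gauss--Bonnet, the proportion of area which it occupies in a finite cover is a
ratio of Euler characteristics. So this proportion is the same for $Y(Z)$ and
$Y(g^{-1}Z)$. As $Y(g^{-1}Z)\subset Y(Z)$, the two sets are equal.

If $Y(Z)\neq\D$, then the geodesics which bound exactly one hull form a
$g$-invariant TLC multicurve. Suppose that $Y(Z)=\D$. A geodesic which meets
the interior of a hull crosses $Z$. Hence $A$ is contained in the boundaries of
the hulls, and $A$ is a TLC multicurve with $gA\subset A$. $\Box$

\st{Lemma 4.4} {\it If $f^p$ is reducible for some $p>0$, then $f$ is reducible
or elliptic.}

\st{Proof} After inverting $f$ we may assume that $f^pC\subset C$. Choose a
tidy $H$ which preserves $C$. By Lemma 3.2, $T^pC$ is supported in $C$. So the
support $A$ of $C+TC+\dots+T^{p-1}C$ satisfies $fA\subset A$, and it covers
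finitely many closed geodesics. Let $\alpha$ be the counting measure on $A$, so
that $f\alpha\leq\alpha$. If $\alpha$ is not filling, then $f$ is reducible by
Proposition 4.3. If $\alpha$ is filling, then
$$
i(\alpha,\alpha)=i(f\alpha,f\alpha)\leq i(f\alpha,\alpha)
$$
forces $f\alpha=\alpha$, and $f$ fixes $X(\alpha)$. $\Box$

\section{The classification theorem}

The following Perron--Frobenius theorem is the analytic part of the
classification. The use of recurrence in its proof comes from the theory of
almost periodic operators \cite{dLG}.

\st{Proposition 5.1} {\it Suppose that $f$ is not elliptic, not reducible and
not lifted, and let $H$ be tidy. Then there are $\lambda>1$ and filling
currents $c^{\pm}\in\C(H)$ such that, for all $\alpha\in\C(H)$,}
$$
\lambda^{-n}T^n\alpha\to i(\alpha,c^-)\,c^+,\qquad
\lambda^{-n}T^{*n}\alpha\to i(\alpha,c^+)\,c^-.
$$

\st{Proof} No nonzero power of $f$ is lifted, and none is reducible by Lemma
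4.4. If $c$ is an eigenvector of $T^p=E_Hf^p$, then its support $A$ satisfies
$f^pA\subset A$. So by Proposition 4.3, every eigenvector of a positive power
of $T$ is filling. The same holds for $T^*$.

Choose eigenvectors $c^+$ of $T$ and $c^-$ of $T^*$ with $i(c^+,c^-)=1$. By
adjointness they have the same eigenvalue $\lambda$, and $\lambda>1$ by
Proposition 3.3. The maps $P=T/\lambda$ and $P^*=T^*/\lambda$ preserve,
respectively, the compact convex sets
$$
\Delta=\{\alpha:i(\alpha,c^-)=1\},\qquad\Delta^*=\{\beta:i(c^+,\beta)=1\}.
$$
Put $\Delta_\infty=\bigcap_nP^n\Delta$. It is compact and convex, and
$P\Delta_\infty=\Delta_\infty$. We show that $\Delta_\infty=\{c^+\}$.

{\it Domination.} Let $c\in\Delta$ be filling and fixed by $P^p$. By Lemma 2.2
there is $C$ such that $\alpha(Q)\leq Cc(Q)+C$ for all $\alpha\in\Delta$ and all
boxes $Q$. Apply this to the boxes $f^{-n}\gamma Q$, $\gamma\in H$, where $p$
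divides $n$, and average over $\gamma$. We obtain
$$
(P^n\alpha)(Q)\leq Cc(Q)+C\lambda^{-n}.
$$
Since $\lambda>1$, we have the inequality of measures
\begin{equation}\label{dom}
\alpha\leq Cc\qquad\mbox{for all }\alpha\in\Delta_\infty.
\end{equation}

{\it Recurrence.} By (F1), the formula
$\max_{\beta\in\Delta^*}|i(\alpha,\beta)-i(\alpha',\beta)|$ defines a metric
which induces the topology of $\Delta$. The map $P$ does not increase this
metric. A surjective $1$-Lipschitz self-map of a compact metric space is an
isometry, and the isometry group is compact. So there are $n_j\to\infty$ with
$P^{n_j}\to id$ on $\Delta_\infty$. Consequently the cone over $\Delta_\infty$
is exactly
$$
\mathcal{K}=\{\alpha\in\C(H):P^{n_j}\alpha\to\alpha\}.
$$

{\it Extreme points.} Let $\alpha,\alpha'\in\mathcal{K}$, and let $\beta$ be
the minimum of these two measures. Every limit point of $P^{n_j}\beta$ is at
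most $\alpha$ and at most $\alpha'$, hence at most $\beta$. It has the same
intersection as $\beta$ with the filling current $c^-$, so it equals $\beta$.
Thus $\beta$, $\alpha-\beta$ and $\alpha'-\beta$ lie in $\mathcal{K}$. It
follows that distinct extreme points of $\Delta_\infty$ are mutually singular.

By (\ref{dom}) with $c=c^+$, the sum of any $k$ distinct extreme points is then
at most $Cc^+$. Intersecting with $c^-$ gives $k\leq C$. So there are finitely
many extreme points. They are permuted by $P$, hence fixed by some $P^p$, hence
filling. By (\ref{dom}) each of them dominates all the others. As they are
mutually singular, there is only one.

Thus $P^n\alpha\to c^+$ for all $\alpha\in\Delta$. This is the first limit, and
the second follows by symmetry. $\Box$

\st{Theorem 5.2} {\it Every element of $\MCG$ is elliptic, reducible or
pseudo-Anosov. A pseudo-Anosov element is neither elliptic nor reducible.}

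\st{Proof} If $f$ is pseudo-Anosov, then $\ell(f^{\pm n}C)$ grows exponentially
for every TLC multicurve $C$. This excludes $f^{\pm1}C\subset C$, and by
(\ref{wol}) it excludes bounded orbits. Now assume that $f$ is neither elliptic
nor reducible.

Suppose first that $f$ is lifted. By \cite{Th}, \cite{FLP} it induces a
pseudo-Anosov map on $\D/H$ for every $H\leq G$ which it normalizes, and there
are arbitrarily small such $H$. Let $\mu^{\pm}$ be its measured laminations,
with $i(\mu^+,\mu^-)=1$, and let $\lambda$ be its dilatation. For
$\alpha\in\C(H)$, the currents $\lambda^{-n}f^n\alpha$ have constant
intersection with $\mu^-$, and their intersection with $\mu^+$ tends to zero.
They are bounded because $\mu^++\mu^-$ is filling. Every limit point is
disjoint from $\mu^+$, which is arational and uniquely ergodic, so it is a
multiple of $\mu^+$. This gives (\ref{ns}) for $f$, and likewise for $f^{-1}$.

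Suppose now that $f$ is not lifted, and apply Proposition 5.1 to each tidy $H$.
The sequence $\lambda^{-n}i(f^nL,L)$ has a positive limit
$\kappa=i(L,c^-)\,i(c^+,L)$. So $\lambda$ and $\kappa$ do not depend on $H$. By
Lemmas 3.1 and 3.2, the limits
$$
\mu^+=\lim\lambda^{-n}f^nL,\qquad\mu^-=\kappa^{-1}\lim\lambda^{-n}f^{-n}L
$$
exist as currents on $\S$. They satisfy $f\mu^{\pm}=\lambda^{\pm1}\mu^{\pm}$.
For tidy $H$, the currents $\mu_H^{\pm}$ are positive multiples of $c^{\pm}$,
and the product of the two factors is $1$. Therefore $\mu^{\pm}$ have positive
intersection with every nonzero TLC current, and (\ref{ns}) holds.

It remains to see that $\mu^{\pm}$ are measurable laminations. Fix a tidy $H$.
Letting $n\to\infty$ in (\ref{mar}) with $\alpha=L$ gives
\begin{equation}\label{lev}
\mu^+_{K\cap H_{[0,a]}}=\lambda^{-a}f^a\mu_H^+,\qquad
\mu^-_{K\cap H_{[-a,0]}}=\lambda^{-a}f^{-a}\mu_H^-
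\end{equation}
for $K$ normal in $H$ and $a$ large. We use this with $K=H$.

If two boxes cross, then one of them has $D\leq2$. By Lemma 2.2, it has
$\mu_H^+$-mass at most $3M(\mu_H^+)$. Given crossing boxes $Q,Q'$, apply this to
$f^{-a}\gamma Q$ and $f^{-a}\gamma Q'$ for $\gamma\in G$. By (\ref{lev}), on
each coset of the closure of $H_{[0,a]}$ in $\hat G$, one of the measures
$\mu^+(Q\times\cdot\,)$ and $\mu^+(Q'\times\cdot\,)$ has mass at most
$3M(\mu^+_H)\lambda^{-a}/[G:H_{[0,a]}]$. So their minimum has total mass at most
$3M(\mu_H^+)\lambda^{-a}$ for all large $a$, and they are mutually singular.
The same argument applies to $\mu^-$. $\Box$

\st{Corollary 5.3} {\it An element whose translation length on $T(\S)$ is zero
fixes a TLC point of $T(\S)$ or a TLC multicurve.}

\st{Proof} By (\ref{wol}), no TLC multicurve has exponentially growing or
exponentially decaying length under iteration of $f^{\pm1}$. So $f$ is not
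pseudo-Anosov, and by Theorems 5.2 and 3.4 we may assume that it is reducible.

Choose a tidy $H$ which preserves a reducing multicurve. Among $H$-invariant
reducing multicurves, let $C$ have the least number of $H$-orbits
$C_1,\dots,C_k$. We may assume that $fC\subset C$. Then
$TC_l=\sum_jt_{jl}C_j$, where $t_{jl}\geq0$ and $\sum_lt_{jl}\leq1$. Since
$\ell(f^nC)=\ell(T^nC)$ does not decay exponentially, the matrix $(t_{jl})$ has
a nonzero fixed vector $w\geq0$. Let $C'$ be the union of those $C_j$ for which
$w_j$ is maximal. For such $j$ we must have $\sum_{C_l\subset C'}t_{jl}=1$,
which means that $C'\subset fC'$. By minimality $C'=C$, so $fC=C$. $\Box$

\section{The action on Thurston's boundary}

We extend (\ref{ns}) from TLC currents to continuous ones.

\st{Lemma 6.1} {\it Let $\xi$ be a continuous current on $\S$ and let
$\epsilon>0$. For every sufficiently small $H$ and every TLC current $\beta$,}
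$$
|i(\xi,\beta)-i(\xi_H,\beta)|\leq\epsilon\,\ell(\beta).
$$

\st{Proof} Let $M$ bound $M(\xi_t)$ for all $t$, and fix $R>8M/\epsilon$. For a
unit tangent vector $v$ of $\D$, let $[x,y]$ be the segment of length $R$
issuing from $v$. For a geodesic $g$, let $s_g$ be the signed distance to $g$,
truncated to $[-\frac12,\frac12]$. Put $\varphi_v(g)=|s_g(x)-s_g(y)|$. This
function is continuous and compactly supported, with values in $[0,1]$. It
agrees with the indicator function of the geodesics crossing $[x,y]$, except on
geodesics which pass within $\frac12$ of $x$ or $y$.

The function $(v,t)\mapsto\xi_t(\varphi_v)$ is continuous and $G$-invariant, and
its domain has compact quotient by $G$. Hence, if $H$ is small,
$$
|\xi_K(\varphi_v)-\xi_H(\varphi_v)|\leq\epsilon R/2
$$
for all $v$ and all $K\leq H$.

The intersection number of a current with a closed geodesic $\beta$ on $\D/K$
is $1/R$ times the integral, over the tangent vectors $v$ of $\beta$, of the
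mass of the geodesics crossing $[x,y]$. Thus
$$
|i(\xi_K,\beta)-i(\xi_H,\beta)|\leq(4M/R+\epsilon/2)\,\ell(\beta).
$$
The lemma follows by (F1). $\Box$

\vskip .2 cm

By the lemma, $i(\xi,\mu):=\lim_Hi(\xi_H,\mu_H)$ exists for every continuous
current $\xi$ and every current $\mu$ on $\S$.

\st{Theorem 6.2} {\it Let $f$ be pseudo-Anosov. Then (\ref{ns}) holds for every
continuous current on $\S$. In particular, the Liouville currents of
$f^{\pm n}X$ converge projectively to $\mu^{\pm}$ for every $X\in T(\S)$. The
same holds for every point of $PML(\S)$ which has positive intersection with
$\mu^{\mp}$.}

\st{Proof} Let $\xi$ be continuous and let $\beta$ be TLC. The numbers
$\lambda^{-n}\ell(f^{-n}\beta)$ are bounded, by (\ref{ns}). So Lemma 6.1 shows
that
$$
\lambda^{-n}i(f^n\xi,\beta)=i(\xi,\lambda^{-n}f^{-n}\beta)
$$
differs from $i(\xi_H,\lambda^{-n}f^{-n}\beta)$ by $O(\epsilon)$, uniformly in
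$n$. The latter tends to $i(\xi_H,\mu^-)\,i(\mu^+,\beta)$. Letting
$\epsilon\to0$ and using (F1) on each finite cover, we obtain
$\lambda^{-n}f^n\xi\to i(\xi,\mu^-)\mu^+$.

For $X\in T(\S)$, the boundary maps of the leaves are uniformly quasisymmetric.
So $(L_X)_t(Q)\geq D(Q)/C-C$ for all $t$ and all boxes $Q$, with one constant
$C$. Applying this along the axis of a closed geodesic $\beta$ gives
$i(L_X,\beta)\geq\ell(\beta)/C$, and hence $i(L_X,\mu^-)>0$. The case of
$f^{-1}$ is the same. $\Box$

\section{An element without periodic points}

The dilatation is an average growth rate over the leaves. We construct an
element for which some curves grow faster than this average, which prevents
$\mu^{\pm}$ from being continuous. A similar loss of regularity occurs in
multiplicative cascades \cite{KP}. To exclude other periodic points we use a
flaring argument in the spirit of Mosher \cite{Mo}.

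\st{Theorem 7.1} {\it There is a pseudo-Anosov element of $\MCG$ which has no
periodic point in $T(\S)\cup PML(\S)$.}

\st{Proof} Passing to a finite cover changes neither $\S$ nor $\MCG$, so we may
assume that $S$ has genus at least $3$. Let $Y\subset S$ be a one-holed torus
with geodesic boundary, and let $\Pi=\pi_1(Y)$. There are surjections of $G$
onto the alternating group ${\rm Alt}(5)$ and onto $\mathbb{Z}/60$ which kill
$\Pi$. Let $A$ and $B$ be their kernels. The covers $S_A=\D/A$ and $S_B=\D/B$
have the same genus, and each contains $60$ disjoint copies of $Y$. Let $Y_A$
and $Y_B$ be the copies at the basepoints. Choose an orientation preserving
homeomorphism $h:S_A\to S_B$ which identifies $Y_A$ with $Y_B$ over $Y$.

Let $u,v\subset Y_B$ be simple closed curves meeting once, with Dehn twists
$\tau_u,\tau_v$. We use the same letters for their images in $Y$. Let $\psi$ be
a pseudo-Anosov map of $W=S_B-Y_B$, extended by the identity. Let $f$ be the
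virtual automorphism $A\to B$ induced by
$$
\tau_u^N\tau_v^{-N}\psi^rh.
$$
We will choose $\psi$, then $r$, then $N$. Note that $f$ normalizes $\Pi$.

Let $\Lambda^{\pm}$ be the attracting and repelling measured laminations of
$\psi$, and put $\Lambda_1^{\pm}=h^{-1}\Lambda^{\pm}$. We identify them with
their preimages in $\D$. The pairs $(\Lambda^+,\Lambda^-)$ are dense in
$PML(W)\times PML(W)$. So we can choose $\psi$ such that $\Lambda^+$ and
$\Lambda_1^-$ project to currents on $S$ which are not proportional.

\vskip .1 cm

{\it Step 1: $G$ is tidy.} Put
$$
A_n=\bigcap_{0\leq k<n}f^{-k}Af^k,\qquad
B_n=f^nA_nf^{-n}=\bigcap_{0\leq k<n}f^kBf^{-k},
$$
with $A_0=B_0=G$. Then $A_n\leq G_{[-n,0]}$ and $B_n\leq G_{[0,n]}$. Each
$B_{n+1}$ is normal in $B_n$ with cyclic quotient, so $B_n$ maps onto the
perfect group $G/A$. Since $f^nA_{n+1}f^{-n}=B_n\cap A$, the groups $A_n$ and
$B_n$ have index $60^n$. The group $A_a\cap B_b$ is conjugate to $A_{a+b}$, so
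it has index $60^{a+b}$. Hence $A_aB_b=G$. From now on $T=E_Gf$.

\vskip .1 cm

{\it Step 2: transversality.} A geodesic on $S_B$ which does not cross
$\Lambda^+$ either lies in $Y_B$ or is asymptotic to a leaf of $\Lambda^+$. So
a current disjoint from $\Lambda^+$ is the sum of a current supported in $Y_B$
and a multiple of $\Lambda^+$. The analogous statements hold for $\Lambda_1^-$
on $S_A$. We deduce two facts.

First, every nonzero $\beta\in\C(G)$ crosses $\Lambda^+$, and likewise
$\Lambda_1^-$. Otherwise its lift to $S_B$ would have the above form and be
invariant under deck transformations. This is impossible, because these move
$Y_B$ into $W$, and $\Lambda^+$ crosses the boundary of every copy of $Y$ other
than $Y_B$.

Second, every leaf of $\Lambda^+$ crosses $\Lambda_1^-$, and conversely.
Suppose that a leaf of $\Lambda^+$ does not. Its closure in $\D/(A\cap B)$ is a
minimal measured lamination, whose image in $S_A$ lies in $Y_A$ or is a
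multiple of $\Lambda_1^-$. The first case is impossible because $\Lambda^+$
does not project into $Y$. The second contradicts the choice of $\psi$, since
$\Lambda^+$ is uniquely ergodic. The converse is proved in the same way.

By minimality and compactness there are now $R,\theta>0$ with the following
property.
\begin{enumerate}
\item[$(*)$] Every segment of length $R$ in a leaf of $\Lambda^+$ is crossed at
angle at least $\theta$ by a leaf of $\Lambda_1^-$, and by a geodesic in the
support of any given nonzero $\beta\in\C(G)$. The same holds with $\Lambda^+$
and $\Lambda_1^-$ exchanged.
\end{enumerate}
A geodesic which meets a leaf of $\Lambda_1^-$ at a very small angle, or is
asymptotic to it, follows that leaf closely and so crosses $\Lambda^+$ at angle
at least $\theta/2$. Hence, after decreasing $\theta$, every geodesic which is
not contained in a lift of $Y_A$ crosses $\Lambda_1^-$ or $\Lambda^+$ at angle
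at least $\theta$.

\vskip .1 cm

{\it Step 3: gates.} A {\it forward gate} is a pair of leaves of $\Lambda_1^-$
which are both crossed by one leaf of $\Lambda_1^+$, and between which the
transverse measure is at least $\delta$. {\it Backward gates} are defined in
the same way, with $\Lambda^+,\Lambda^-$ in place of $\Lambda_1^-,\Lambda_1^+$.
By compactness we can fix $\delta>0$ so that a geodesic which crosses
$\Lambda_1^-$ at angle at least $\theta$ crosses both leaves of a forward gate,
within distance $1$ of that crossing and at angles at least $\theta/2$. We
require the same for $\Lambda^+$ and backward gates.

Let $(m,m')$ be a forward gate. Then $fm$ and $fm'$ are leaves of $\Lambda^-$
crossed by one leaf of $\Lambda^+$. The transverse measure between them is at
least $\delta$ times the $r$-th power of the dilatation of $\psi$. So their
distance tends to infinity with $r$, uniformly in the gate and in $N$. A
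geodesic which crosses this leaf of $\Lambda^+$ at a definite angle, far from
both $fm$ and $fm'$, separates $fm$ from $fm'$. By $(*)$ we can therefore fix
$r$ so that, for all $N$ and all forward gates:
\begin{enumerate}
\item[(i)] $fm$ and $fm'$ are separated by the leaves of two successive forward
gates;
\item[(ii)] $fm$ and $fm'$ are separated by a geodesic in the support of any
given nonzero $\beta\in\C(G)$.
\end{enumerate}
We require the same for $f^{-1}$ and backward gates. By (i) and induction,
$f^nm$ and $f^nm'$ are separated by $2^n$ successive gates. Thus
\begin{equation}\label{flare}
d(f^nm,f^nm')\to\infty.
\end{equation}

\vskip .1 cm

{\it Step 4: $f$ is pseudo-Anosov.} The support of each nonzero
$\alpha\in\C(G)$ contains a geodesic through a forward gate. So (ii) gives
$i(T\alpha,\beta)>0$ for all nonzero $\alpha,\beta\in\C(G)$. Hence $T$ and
$T^*$ have filling eigenvectors $c^+$ and $c^-$, with a common eigenvalue
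$\lambda$.

The element $f$ acts on $H_1(Y)$ by a matrix of trace $N^2+2$. So the lengths
of the curves $f^{\pm n}u\subset Y$ on $S$ grow at least like $N^{2n}$. Thus $f$
is not elliptic when $N\geq2$, and $\lambda>1$ by Proposition 3.3.

Let $C$ be a TLC multicurve, invariant under a normal subgroup $K$ of $G$. By
(\ref{mar}), for a fixed large $a$ and all $n\geq a$,
$$
i(f^{-n}C,c^+)=i(C,f^nc^+)=\lambda^{n-a}\,i(C,f^ac^+)\to\infty.
$$
Similarly $i(f^nC,c^-)\to\infty$. So $f$ is not reducible, and it is
pseudo-Anosov by Theorem 5.2. By (\ref{ns}) its dilatation is $\lambda$, and we
may take $c^{\pm}=\mu_G^{\pm}$.

\vskip .1 cm

{\it Step 5: for large $N$, neither of $\mu^{\pm}$ is continuous.} For a simple
closed curve $w$ on a closed surface, the ordinary intersection numbers satisfy
$$
i(\tau_w^{\pm N}\alpha,\beta)\leq N\,i(\alpha,w)\,i(w,\beta)+i(\alpha,\beta).
$$
Apply this twice on $S_B$. For $\alpha,\beta\in\C(G)$ we get
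$$
i(T\alpha,\beta)\leq\frac{N^2}{60}\,i(\alpha,v)\,i(u,\beta)
+C_0N\ell(\alpha)\ell(\beta),
$$
where $C_0$ does not depend on $N$. Suppose that $\lambda\geq N^2$, and take
$\alpha=c^+/\ell(c^+)$. The choice $\beta=v$ gives $i(\alpha,v)=O(1/N)$. The
choice $\beta=L$ then gives $\lambda=O(N)$. So we can fix $N$ with
$\lambda<N^2$.

If $\mu^+$ were continuous, then by (\ref{lev}) the numbers
$M(\lambda^{-n}f^nc^+)$ would be bounded. But the $f^nc^+$-mass of the geodesics
crossing a fundamental segment of the axis of $u\in\Pi$ is the intersection
number on $S$ of $c^+$ with the curve $f^{-n}u$. As $c^+$ is filling, this
grows at least like $N^{2n}$, a contradiction. The same argument applies to
$\mu^-$.

\vskip .1 cm

{\it Step 6: a continuous current $\xi$ such that the support of $\xi_1$
contains a geodesic through a forward gate has $i(\xi,\mu^-)>0$.} Choose a box
$Q$ of geodesics through this gate $(m,m')$, a normal subgroup $K$ of $G$ and
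$\eta>0$, such that $\xi_t(Q)\geq\eta$ for $t\in\hat K$. By (\ref{flare}) and
Lemma 2.2, for large $a$ the geodesics which strictly separate $f^am$ from
$f^am'$ have positive $c^-$-mass. Put $K'=K\cap G_{[-a,0]}$. By (\ref{lev}),
for large $a$ there is a box $Q'$ crossing $Q$ with $\mu^-_{K'}(Q')>0$.

The compact set $Q\times Q'$ of crossing pairs meets each $G$-orbit in at most
$k$ points, for some $k$. So for every normal subgroup $H$ of $K'$,
$$
i(\xi_H,\mu^-_H)\geq\frac{1}{k[G:H]}\sum_{\gamma\in K'/H}
\xi_H(\gamma Q)\,\mu_H^-(\gamma Q')
\geq\frac{\eta\,\mu^-_{K'}(Q')}{k[G:K']}.
$$
This proves the claim. In the same way, a backward gate gives
$i(\xi,\mu^+)>0$.

\vskip .1 cm

{\it Step 7: conclusion.} By Theorem 6.2, $f$ has no periodic point in $T(\S)$.
Suppose that $[\xi]\in PML(\S)$ is periodic. If some $f^j\xi$ had positive
intersection with $\mu^{\mp}$, then by Theorem 6.2 it would be a multiple of
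$\mu^{\pm}$, contrary to Step 5. So by Steps 2, 3 and 6, every leaf of every
$f^j\xi_1$ lies in a lift of $Y_A$.

Let $\tilde Y$ be the lift of $Y$ stabilized by $\Pi$. The lifts of $Y_A$ are
the sets $\gamma\tilde Y$ with $\gamma\in A$, and $f$ takes the geodesics in
$\gamma\tilde Y$ to those in $(f\gamma f^{-1})\tilde Y$. Let $\Sigma$ be the set
of $\gamma\in G$ such that $\gamma\tilde Y$ contains a leaf of $\xi_1$. It
follows that $\Sigma\subset A_n$ for all $n$. But $\Sigma$ is nonempty, and by
the continuity of $\xi$ it contains a coset of a finite index subgroup of $G$.
This contradicts $[G:A_n]=60^n$. $\Box$

\end{document}
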